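# Triviality of Kac ferromagnets with an arbitrary reference measure in dimension $d\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling limits of Ising and $\varphi^4$ ferromagnets are Gaussian in dimension $d\ge4$, by theorems of Aizenman, Fröhlich, and Aizenman and Duminil-Copin. These theorems rest on correlation inequalities that fail for general spins.

We prove triviality with no assumption on the shape of the single-spin measure, for the lattice Yukawa interaction of fixed, sufficiently large range. Uniformly over compactly supported measures on $\mathbb R^m$, temperatures and ergodic Gibbs states, the fluctuation field of the magnetization is asymptotically a free field, and it has no anomalous dimension up to the correlation length. In particular, every phase either has exponentially decaying spin correlations or scales to a nonzero massless Gaussian free field.

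## 1 Introduction

The triviality problem asks whether a short-range ferromagnet in dimension $d\ge4$ can have an interacting scaling limit when its parameters are adjusted with the lattice spacing. The expected answer is negative for every choice of spins. In low dimension that choice matters: in the plane, Kac models with Ising spins lead to $\Phi^4_2$ [MW17], while Blume–Capel spins can lead to $\Phi^6_2$ [SW18].

Two kinds of results are available. The first uses correlation inequalities. Aizenman [Aiz82] and Fröhlich [Frö82] treated $d>4$, and Aizenman and Duminil-Copin [AD21] treated $d=4$; see [Pan23, DMPS26] for other interactions. These methods apply to scalar spins in the Griffiths–Simon class and, in part, to two-component $|\varphi|^4$ spins.

The second kind uses the renormalization group. It covers the weakly coupled $|\varphi|^4$ model near its critical point [GK85, FMRS87, BBS14, Par25] and the $m$-vector model at low temperature [Bal95]. Large fields are controlled there through the explicit form of the potential, for instance through the positivity of the quartic coupling.

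Neither approach covers a general single-spin measure. Such a measure need not have any symmetry. Its quartic coupling may vanish or be negative, and a critical phase may coexist with other phases. Non-polynomial potentials have been proposed as a way around triviality [HH96], and the absence of a theorem for multi-component and non-polynomial models is stressed in [Rom23].

In this article we solve the problem for the Kac interaction
$$J_\gamma=\gamma^2(\gamma^2-\Delta)^{-1},\qquad \gamma\le\gamma_0(d,m).$$
The range $\gamma^{-1}$ need not tend to infinity, and $\gamma_0$ does not depend on the single-spin measure. That measure may therefore be tuned freely with the lattice spacing, for example to a multicritical point of any order. We show that every scaling limit with positive correlation length is a free field. As an application, every phase with infinite correlation length of the Ising, $m$-vector, Potts or Blume–Capel model with this interaction scales to a massless free field. We need both the smallness of $\gamma$ and the reflection positivity of $J_\gamma$; strongly coupled nearest-neighbour models are not covered.

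The proof is a block spin analysis in the tradition of Gawędzki–Kupiainen and Bałaban [GK85, Dim13], with covariances of finite range as in [BGM04]. It follows a given Gibbs state, so no parameter is tuned. At each scale the field is almost Gaussian outside a random set of defects. The weights of the defects are nonnegative, and we never bound them pointwise. We only bound the probability that defects occur, starting from Gaussian domination [FSS76]. Bad regions of a single renormalization map were treated probabilistically in [BCO06]. The signs of the effective couplings come from the fact that translating the field cannot lower the mean energy of a Gibbs state. In $d=4$ we combine this with the positivity of the one-loop term observed by Coleman and Gross [CG73].

Section 2 contains the model and the main theorem. Section 3 describes one block spin step, and Section 4 gives the flow of the couplings to first order. Section 5 treats the marginal coupling and completes the proof. Estimates on Gaussian kernels are in the appendix.

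## 2 Models and main theorem

Fix $d\ge4$ and $m\ge1$. Fields are maps $\mathbb Z^d\to\mathbb R^m$, and $(f,g)=\sum_xf_x\cdot g_x$. Lattice distances are in the supremum norm, unless we write $|x|_2$. Inequalities between symmetric matrices are in the sense of quadratic forms. Constants $c,C>0$ depend only on $d$ and $m$.

Let $\Delta$ be the lattice Laplacian, so that $-\Delta$ has symbol $2\sum_i(1-\cos p_i)$. Let $\nu$ be a compactly supported probability measure on $\mathbb R^m$, called the reference measure. We consider spins with a priori law $\nu$ and Hamiltonian
$$-\frac12\sum_{x,y}J_\gamma(x-y)\,\sigma_x\cdot\sigma_y .$$
A *phase* is a translation invariant ergodic Gibbs measure $\mu$. Its correlation length is
$$\xi=\inf\Big\{R>0:\ \sup_xe^{|x|/R}\|\mathrm{Cov}(\sigma_0,\sigma_x)\|<\infty\Big\}\in[0,\infty].$$

**Remark 2.1.** No constant below depends on $\nu$ or on the size of its support. The inverse temperature, an external field and the diagonal term $J_\gamma(0)$ can thus be absorbed in $\nu$. This set-up, in which the logarithmic Laplace transform of a $\gamma$-dependent reference measure plays the role of the potential, is used in [Ibe17] to obtain $\Phi^{2n}_2$ in dimension two.

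### 2.1 The auxiliary field

Let $\phi$ be the sum of $\gamma^{-1}J_\gamma\sigma$ and an independent centred Gaussian field with covariance $(\gamma^2-\Delta)^{-1}$. This is the Hubbard–Stratonovich transformation. By the Cameron–Martin formula, the spins are independent given $\phi$, with laws proportional to $e^{\gamma\phi_x\cdot s}\nu(ds)$. Moreover $\phi$ is a Gibbs field for the nearest-neighbour Hamiltonian
$$\tfrac12(\phi,-\Delta\phi)+\sum_xU(\gamma\phi_x),\qquad U(u)=\tfrac12|u|^2-\log\int e^{u\cdot s}\nu(ds)+\text{const}. \tag{2.1}$$
We choose the constant so that $\min U=0$.

**Lemma 2.2.** *In every phase, for all $f\in\ell^1$,*
$$\mathbb E\,e^{(f,\phi-\mathbb E\phi)}\le e^{\frac12(f,(-\Delta)^{-1}f)}. \tag{2.2}$$
*If $\gamma$ is small, then $y\mapsto U(\gamma(\mathbb E\phi_0+y))$ is analytic and bounded by $1$ on $\{y\in\mathbb C^m:|y|\le c/\gamma\}$.*

*Proof.* Gaussian domination [FSS76] states that on a torus of even side, for any single-site potential in (2.1), one has $\mathbb E e^{(\phi,-\Delta g)}\le e^{\frac12(g,-\Delta g)}$. In terms of the spins,
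$$\mathbb E_{\rm torus}\,e^{(f,\sigma)}\le e^{\frac12(f,\mathcal Cf)}\quad\text{if }\textstyle\sum_xf_x=0,\qquad \mathcal C=1+\gamma^2(-\Delta)^{-1}.$$

Take $f=-\Delta g$ with $g$ finitely supported. Distant translates of $f$ are then $\mathcal C$-orthogonal. Tile the torus by $I$ cubes of side $2R$. Let $a_i$ be the average of $e^{(f(\cdot-x),\sigma)}$ over $x$ in the central cube of side $R$ of the $i$-th tile. For large $R$ we get $\mathbb E_{\rm torus}\prod_ia_i\le e^{I(f,\mathcal Cf)/2}$.

The spins are bounded and $J_\gamma$ is summable. Hence the marginal of $\mu$ on the corresponding box has density at most $e^{o(I)}$ with respect to the torus measure. Jensen's inequality gives $\mathbb E_\mu\log a_1\le\frac12(f,\mathcal Cf)$. Letting $R\to\infty$, the ergodic theorem gives $\log\mathbb E_\mu e^{(f,\sigma)}\le\frac12(f,\mathcal Cf)$.

This extends to $g\in\ell^1$. For general $f$ take $g=(t-\Delta)^{-1}f$, so that $-\Delta g=f-tg$. By ergodicity, $(tg,\sigma)\to(f,\mathbb E\sigma)$ in $L^2$ as $t\to0$, and these variables are bounded. So the inequality holds for $\sigma-\mathbb E\sigma$ and all $f\in\ell^1$. Returning to $\phi$ gives (2.2).

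For the second claim, translate $\phi$ by a constant $y$ on a large cube. By Jensen's inequality the mean change of energy is nonnegative, and therefore $\mathbb EU(\gamma\phi_0)\le\mathbb EU(\gamma\phi_0+\gamma y)$. Choose $y$ so that $\gamma(\mathbb E\phi_0+y)$ minimizes $U$. Since $\nabla^2U\le1$, we obtain $\mathbb EU(\gamma\phi_0)\le C\gamma^2$. Also $|\nabla U|^2\le2U$, so $\sqrt U$ is Lipschitz and $U(\gamma\mathbb E\phi_0)\le C\gamma^2$.

Finally, $e^{-U}$ is the convolution of a positive measure with a standard Gaussian, so $|e^{-U(u+iv)}|\le e^{|v|^2/2}$. By Cauchy's estimate, $|e^{-U}-1|\le\frac12$ in a complex ball of fixed radius around $\gamma\mathbb E\phi_0$. ∎

### 2.2 Rescaling

For $f\in C_c^\infty(\mathbb R^d;\mathbb R^m)$ put $f_L(x)=L^{-(d+2)/2}f(x/L)$. The fluctuation field is
$$X_L(f)=\gamma^{-1}(f_L,\sigma-\mathbb E\sigma).$$

We study it through block spins. Given an odd integer $K\ge3$, the block $u\in\mathbb Z^d$ is the cube of side $K$ centred at $Ku$. From a field $Y$ we form
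$$Y'=QY+\zeta,\qquad (QY)_u=K^{-(d+2)/2}\sum_{x\in\text{block }u}Y_x, \tag{2.3}$$
where $\zeta$ is an independent standard white noise. We start from $Y^{(0)}=\phi-\mathbb E\phi$ and iterate, with block sides $K_0,K_1,\dots$ chosen later. We call $Y^{(k)}$ the field at *level* $k$, and set $L_k=K_0\cdots K_{k-1}$.

Let $\bar G$ be the covariance obtained by applying the same operations to the massless lattice free field. By (2.2), at every level,
$$\mathbb Ee^{(f,Y)}\le e^{\frac12(f,\bar Gf)},\qquad 0\le\bar G(x)\le C(1+|x|)^{2-d},\qquad \widehat{\bar G}(p)\le C|p|^{-2}. \tag{2.4}$$

### 2.3 Limiting field

For symmetric matrices $M\ge0$ and $Z>0$, the free field with mass matrix $M$ and stiffness $Z$ is the centred Gaussian field with variance
$$v_{M,Z}(f)=\int_{\mathbb R^d}\hat f(p)^*(M+Z|p|^2)^{-1}\hat f(p)\,\frac{dp}{(2\pi)^d}.$$
Our main result is proved in Section 5.

**Theorem 2.3.** *There are $\gamma_0,c,C>0$, depending only on $d\ge4$ and $m$, with the following property. Let $\gamma\le\gamma_0$, let $\nu$ be any reference measure and let $\mu$ be any phase. For every $L\ge\gamma^{-1}$ there are symmetric matrices $M_L\ge0$ and $Z_L$, with $\|Z_L-I\|\le\gamma^c$, such that:*

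1. *For every test function $f$, with $v=v_{M_L,Z_L}(f)$,*
$$\big|\mathbb Ee^{iX_L(f)}-e^{-v/2}\big|+\big|\mathbb EX_L(f)^2-v\big|\le \frac{C_f}{\gamma L}+C_f\begin{cases}(\log L)^{-c},&d=4,\\ L^{-c},&d\ge5,\end{cases}$$
*where $C_f$ depends only on $d,m,f$.*
2. *If $L\le\xi$, then $M_L$ has an eigenvalue at most $C$.*
3. *For fixed $\gamma,\nu,\mu$, the finite-dimensional distributions of $X_L$ converge as $L\to\infty$. The limit is the centred Gaussian field with covariance $\mathsf S(-\Delta)^{-1}$, for a matrix $\mathsf S\ge0$. Moreover $\mathsf S\neq0$ if and only if $\xi=\infty$.*

**Corollary 2.4.** *Consider any sequence of reference measures and phases, with $\gamma_j\le\gamma_0$, $L_j\le\xi_j$ and $\gamma_jL_j\to\infty$. Suppose that $a_jX_{L_j}$ converges in finite-dimensional distributions for some numbers $a_j>0$. Then the limit is a centred Gaussian field with covariance*
$$\sum_ie_i\otimes e_i\,(m_i^2-\Delta)^{-1},\qquad e_i\in\mathbb R^m,\quad 0\le m_i<\infty,$$
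*with at most $m$ terms. If the limit is not zero, then $a_j$ stays bounded away from $0$ and $\infty$.*

*Proof.* Diagonalize $Z_{L_j}^{-1/2}M_{L_j}Z_{L_j}^{-1/2}$. Any subsequence has a further subsequence along which $Z_{L_j}$ and the eigenvectors converge, and the eigenvalues converge in $[0,\infty]$. By part 1, $X_{L_j}$ converges along it to a field of the stated form. This field is not zero by part 2. Hence $a_j$ is bounded along that subsequence, and both claims follow. ∎

## 3 The block spin field

We fix a large integer $N$ and a small $b>0$, both depending only on $d$, and put $D=\lceil4N/b\rceil$. A small parameter $\lambda$ will measure the strength of the interaction. Set
$$n=\log(1/\lambda),\qquad K=\text{the least odd integer}\ge\lambda^{-b}.$$
We write $a\lesssim a'$, or $a=O_*(a')$, if $|a|\le n^Ca'$. In a factor $K^C$ the exponent depends on $d$, but never on $b$ or $N$. We can therefore choose $b$ so that all such factors are below $\lambda^{-1/(100d)}$. Every statement is for $\lambda$ small enough in terms of $d$ and $m$.

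### 3.1 Sparse sets

A massless field can be large on a whole cube at a cost much smaller than the volume. We therefore ask for Peierls bounds only on sets of low dimension.

A finite set $S$ is *$\rho$-thin* if each subset with $j$ points has diameter at least $\rho(j-1)^{2/3}$. A random set $X$ is *$(q,\rho)$-sparse* if $\mathbb P(S\subset X)\le q^{|S|}$ for every $\rho$-thin $S$. We also use this notion with $S$ restricted to a region. The next lemma then holds in the region shrunk by the distances involved.

**Lemma 3.1.** *Let $X$ and $\tilde X$ be $(q,\rho)$-sparse, with $\rho\ge1$.*

(a) *$X\cup\tilde X$ is $(4\sqrt q,\rho)$-sparse. Adding sites to $X$ conditionally independently, each with probability at most $q'$, gives a $(q+q',\rho)$-sparse set.*

(b) *The $R$-neighbourhood of $X$ is $((2R+1)^dq,\rho+2R)$-sparse. The set of blocks meeting $X$ is $(K^dq,1+\rho/K)$-sparse.*

(c) *Consider the sites $x$ such that $X$ has $N$ points within distance $R$ of $x$ at mutual distances at least $N\rho$. They form a $((2R+1)^{dN}q^N,2R+2N\rho)$-sparse set.*

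(d) *Suppose $C\rho^d\sqrt q\le1$. The probability that $X$ contains a path with steps at most $\rho$ from a given site to distance $t$ is at most $q^{ct/\rho}$.*

(e) *Let $Y$ satisfy (2.4). Let $\omega_x\in\mathbb R^m$ be linear in $Y$ and in an independent white noise, with coefficients bounded by $k(x-\cdot)$. Then $\{x:|\omega_x|>t\|k\|_1\}$ is $(2me^{-ct^2},1)$-sparse.*

*Proof.* In (a), one of the two sets contains half of $S$. The second claim follows by summing over the value of $S\cap X$.

In (b) and (c), choose for each point of $S$ one witness in $X$, respectively $N$ witnesses. The triangle inequality shows that the witnesses form a $\rho$-thin set. A union bound concludes.

For (d) we use a binary coarse-graining as in [GRS22]. Put $t_0=0$ and $t_{k+1}=2(t_k+\rho)+2^{2(k+1)/3}\rho$, so that $t_k\le C2^k\rho$. Stop a path when it first reaches distance $t_{k+1}$. Starting from its two ends we find two subpaths reaching distance $t_k$, at mutual distance at least $2^{2(k+1)/3}\rho$. By iteration, a path reaching distance $t_k$ contains a $\rho$-thin set of $2^k$ points. Locate each subpath of generation $i$ on a grid of mesh $2^i\rho$. There are $C$ choices given its parent, so at most $(C\rho^d)^{2^k}$ sets arise.

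For (e), the $j$-th nearest neighbour of a point in a $1$-thin set $S$ is at distance at least $j^{2/3}/2$. Since $d\ge4$, it follows that $\sum_{y\in S}\bar G(x-y)\le C$ for $x\in S$. Choose a coordinate and a sign at each point of $S$, and apply the exponential Chebyshev inequality to the sum. ∎

### 3.2 Gaussian fields with defects

An *interaction* of range $r$ is a formal sum $V$ of monomials in the coordinates of $Y$, of degree between $1$ and $D$ and diameter at most $r$. We require it to be invariant under all lattice automorphisms. Its part of degree $j$ is $V_j$. The norm $\|V\|$ is the sum of the absolute coefficients of the monomials involving the origin.

A *kernel* is a symmetric operator $A$ of range $r\le n^2$, with the same invariance and with operator norm at most $5d$. Its symbol is real and symmetric, and
$$\hat A(p)=M+Z|p|^2+O_*(|p|^4).$$
With $c_0=(4+2d\pi^2)^{-1}$, we call $A$ *admissible* with accuracy $\delta\le1/10$ if
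$$\hat A(p)\ge c_0|p|^2\ \text{ on }[-\pi,\pi]^d,\qquad \pm(Z-I)\le\delta+3M. \tag{3.1}$$

**Definition 3.2.** The field $Y$ at some level has the *$\lambda$-representation* $(A,V)$ if there are

- numbers $r,\rho\le n^2$, $P\in[n^{6d},n^{8d}]$ and $s<\infty$, such that $A$ and $V$ have range $r$;
- an invariant family of weights $w(W,Y)\ge0$, indexed by finite sets $W$ and depending only on $Y$ within distance $r$ of $W$,

with the following property. Take a large centred cube $\Lambda$. Mark the sites of $\Lambda$ lying over two given sites $x_1,x_2$ of the original lattice. Let $\Sigma$ consist of the marks and the inner boundary of $\Lambda$. Then there is a random set of *defects* $X$, with $\Sigma\subset X\subset\Lambda$, such that $(\sigma_{x_1},\sigma_{x_2},Y|_\Lambda,X)$ has density proportional to
$$e^{-\frac12(Y,AY)-V(Y)}\prod_{x\notin X}\mathbf 1_{|Y_x|\le P}\prod_Ww(W,Y). \tag{3.2}$$
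Here $W$ runs over the $r$-connected components of $X$. Components within distance $s$ of $\Sigma$ may carry other nonnegative weights with the same locality. The spin $\sigma_{x_i}$ enters only the weight of the component containing its mark. Finally, $X$ is $(\lambda^{40d},\rho)$-sparse at distance greater than $s$ from $\Sigma$.

The marks are needed only in Lemma 5.5.

The Gaussian part of one step is described by
$$H=A+Q^*Q,\qquad \mathcal A=H^{-1}Q^*,\qquad A^\flat=1-QH^{-1}Q^*,\qquad B=H^{-1/2}. \tag{3.3}$$
By Lemma A.1, the last three operators can be truncated at a distance of $r_1=Cn$ blocks, with errors below $\lambda^{2N}$ in all the norms we use. Outside the appendix the same letters denote the truncated operators.

**Proposition 3.3.** *Let $Y$ have a $\lambda$-representation $(A,V)$ with $A$ admissible and $\|V\|\le\varepsilon$, where $\lambda\le\varepsilon\le\lambda^{1/10}$. Then $Y'$ has a representation $(A^\flat,V^\flat)$ with $r,\rho\le Cn$, with $P=n^{7d}$, with $\lambda^{80d}$ in place of $\lambda^{40d}$, and with*
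$$\|V^\flat_j\|\lesssim\varepsilon K^{d-j(d-2)/2}. \tag{3.4}$$
*In particular it is a $\tilde\lambda$-representation for every $\tilde\lambda\in[\lambda^2,\lambda^{1/5}]$.*

*Proof.* We use a device of Edwards–Sokal type [ES88]. Suppose a density contains a factor $e^g$ with $|g|\le a$. Write $e^g=e^{-a}(1+f)$ with $f\ge0$, and attach a variable that is *open* with conditional probability $f/(1+f)\le2a$. Up to a constant, the factor becomes $f$ if the variable is open and $1$ otherwise. We call this *expanding* the factor. All the constructions below respect the lattice symmetries and, away from $\Sigma$, do not depend on $\Lambda$.

*Step 1: the interaction becomes a set of defects.* Write $V=\sum_xV^x$, sharing each monomial equally among its sites. If $\operatorname{dist}(x,X)>r$, then $|V^x|\le\varepsilon P^D\lesssim\varepsilon$, and we expand $e^{-V^x}$. The other factors, with the corresponding constants, go into the weights.

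Let $X_1$ be the union of $X$ and the open sites. Then $(Y,X_1)$ has a density of the form (3.2), with $V=0$, range $2r$ and new weights $w_1$. By Lemma 3.1(a), $X_1$ is $(O_*(\varepsilon),\rho)$-sparse.

*Step 2: independent coordinates.* Including $Y'$ multiplies the density by $e^{-|Y'-QY|^2/2}$. Substitute $Y=\mathcal AY'+B\omega$, with the operators restricted to $\Lambda$. Completing the square gives
$$\tfrac12(Y,AY)+\tfrac12|Y'-QY|^2=\tfrac12(Y',A^\flat Y')+\tfrac12|\omega|^2+\sum_u\mathcal R_u .$$
Each $\mathcal R_u$ is a quadratic form in the variables within $3r_1$ blocks of $u$. Away from the boundary, its coefficients have absolute sum at most $\lambda^{N+3}$.

Let $\omega^u$ be the restriction of $\omega$ to block $u$. Call it *good* if $\|\omega^u\|_\infty\le\lambda^{-1}$ and $\|B\omega^u\|_\infty\le n^{4d}$. A block $u$ is *hard* in any of the following cases:

1. it is within distance $s+10Kr_1$ of $\Sigma$;
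2. $|Y'_u|>n^{7d}$, or $\omega^u$ is not good;
3. it contains a point of $X_1$ within distance $2r$ of a site where $|Y|>n$;
4. the factor $e^{-\mathcal R_u}$ is open.

In case 4 we expand only the factors more than $3r_1$ blocks away from all blocks of types 1 and 2. In that region $|\mathcal R_u|\le\lambda^N$. There we also have $|Y|\le Cr_1^dn^{4d}\le P$, so the indicators in (3.2) equal $1$.

Put $R_1=20Kr_1$. Let $\mathcal D$ be the union of $X_1$ and the hard blocks, and call its $R_1$-connected components *clusters*. Besides the Gaussian factors, the density contains one indicator for each block that is not hard, excluding case 2. Every other factor belongs to a single cluster and involves only variables within $R_1/3$ of it.

The $\omega^u$ are independent under the Gaussian measure. Integrating them, we find that $(Y',\mathcal D)$ has density proportional to
$$e^{-\frac12(Y',A^\flat Y')}\prod_{u\text{ not hard}}\mathbf 1_{|Y'_u|\le n^{7d}}\prod_{W\text{ cluster}}z(W,Y'),\qquad z\ge0. \tag{3.5}$$

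*Step 3: hard blocks are sparse.* Call a site *crowded* if it is as in Lemma 3.1(c), for the set $X_1$ and $R=4NR_1$. We claim that, away from $\Sigma$,
$$\text{the hard blocks and the blocks with a crowded site form a }(\lambda^{cN},Cn)\text{-sparse set}, \tag{3.6}$$
with $c$ independent of $N$.

Lemma 3.1 gives this for crowded sites, for case 4, and for blocks near which $|Y|>n$, $|Y'|>n^{7d}$ or $|\omega|>\lambda^{-1}$. For the last of these we use the bound on $B^{-1}$ in Lemma A.1(a). It remains to treat a block $u$ with $\|B\omega^u\|_\infty>n^{4d}$ that has no crowded site and none of these large values within distance $R_1$.

For such a block there are a site $x$ and a signed coordinate vector $e$ such that $f=\mathbf 1_uB\delta_xe$ satisfies $(f,\omega)\ge cn^{4d}$. Put $h=Bf$. By Lemma A.1(b), $\|h\|_\infty\le C$ and $(h,Hh)\le C$. The gradient of the quadratic form with respect to $Y$ is $\mathcal F=AY+Q^*(QY-Y')$, and $(h,\mathcal F)=(f,\omega)+o(1)$.

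Let $\tilde h$ be $h$ set to zero within distance $2r$ of $X_1$. As there is no crowded site, this changes at most $Cn^{2d}$ values. At these sites $|\mathcal F|\le Cr^{d/2}n\le Cn^{d+1}$. Hence
$$(\tilde h,\mathcal F)\ge cn^{4d},\qquad(\tilde h,H\tilde h)\le Cn^{2d}.$$

Now let $S$ be a $Cn$-thin set of such blocks. Fix $X_1$, $Y'$ and the choices of $x$ and $e$. The translation $Y\mapsto Y-\sum_{u\in S}\tilde h_u$ preserves the weights $w_1$ and the indicators. It multiplies the density by at least $e^{cn^{4d}|S|}$. The event therefore has probability at most $e^{-cn^{4d}|S|}$. There are at most $K^{C|S|}$ choices, which proves (3.6).

*Step 4: small clusters.* A cluster is *small* if it contains no hard block and no $N$ points at mutual distances at least $N\rho$. Its diameter is then at most $2NR_1$, and its $2r$-neighbourhood $W^+$ has at most $Cn^{2d}$ sites.

Let $\mathcal L$ be the union of the other clusters. Each point of $\mathcal L$ is crowded or lies within $4NR_1$ of a hard block. Indeed, either its cluster stays within distance $3NR_1$ of it, or a path in the cluster crosses $N$ concentric shells separated by $R_1$. So the blocks meeting $\mathcal L$ also satisfy (3.6).

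For a small cluster, with $Y=\mathcal AY'+B\omega$ and $\omega$ a standard white noise,
$$z(W,Y')=\mathbb E\big[w_1(W,Y)\mathbf 1_{|Y|\le n\text{ on }W^+}\ \big|\ \text{all }\omega^u\text{ near }W\text{ are good}\big].$$
Here $w_1(W,\cdot)$ is the product of the weights of the components of $W$.

Without the conditioning, $Y|_{W^+}$ is Gaussian with mean $a=(\mathcal AY')|_{W^+}$ and a covariance $C_W\ge c$. Given $Y|_{W^+}=y$ with $\|y\|_\infty\le n$, the field $\omega$ has covariance at most $1$ and a mean of Euclidean norm at most $Cn^{d+1}$. All nearby $\omega^u$ are then good with probability at least $1-e^{-n^2}$. Thus $z=(1+O(e^{-n^2}))z_0$, where
$$z_0(W,Y')=\int\exp\Big((a,C_W^{-1}y)-\tfrac12(a,C_W^{-1}a)\Big)\,\pi_W(dy)$$
and $\pi_W$ is a positive measure on $\{\|y\|_\infty\le n\}$ that does not depend on $Y'$. Call its total mass $\bar z(W)$.

The kernel of $\mathcal A$ is $O(K^{1-d/2})$. Hence $\frac12\bar z\le z\le2\bar z$ whenever $|Y'|\le n^{7d}$ near $W$. Moreover, the Taylor coefficients of $z_0$ of degree $j$ have absolute sum at most
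$$\bar z(W)\,(n^CK^{1-d/2})^j. \tag{3.7}$$

We bound $\bar z$ by a probability. For $W$ far from $\Sigma$, formula (3.5) gives
$$\mathbb P(W\text{ is a cluster})=\mathbb E\big[z(W,Y');\ \operatorname{dist}(W,\mathcal D)>R_1\big]\ge\tfrac14\bar z(W),$$
because the event on the right has probability at least $\frac12$ by Steps 1 and 3. Consequently
$$\sum_{W\ni x}\bar z(W)\le4\,\mathbb P(x\in X_1)\lesssim\varepsilon. \tag{3.8}$$

*Step 5: summing the small clusters.* Given $Y'$ and $\mathcal L$, the small clusters form a hard-core gas at distance greater than $R_1$ from $\mathcal L$. By (3.8), the sum of $2\bar z$ over the clusters incompatible with a given one, or meeting a given block, is at most some $\alpha\lesssim\varepsilon K^d$. In particular $\alpha\le\lambda^{1/11}$.

We use the Mayer expansion with the tree-graph bound [Bry86]. It states that, for such $\alpha$, the logarithm of the partition function is an absolutely convergent sum
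$$\sum_{\mathbf W}\varphi^T(\mathbf W)\prod_iz(W_i,Y')$$
over tuples $\mathbf W=(W_1,\dots,W_j)$ with connected incompatibility graph. Moreover, the numbers $\bar z(\mathbf W)=|\varphi^T(\mathbf W)|\prod_i2\bar z(W_i)$ sum to at most $(C\alpha)^j$ over the tuples of length $j$ meeting a given block.

Define $-V^\flat$ as the sum, over all tuples in $\mathbb Z^d$ of length at most $N$, of the Taylor terms of degrees $1,\dots,D$ of $\varphi^T(\mathbf W)\prod_iz_0(W_i,Y')$. Then (3.4) follows from (3.7).

Up to a constant, the logarithm equals $-V^\flat+\sum_{\mathbf W}e_{\mathbf W}$, plus terms that cancel the tuples of length at most $N$ within distance $R_1$ of $\mathcal L$. Those terms go into the weight of $\mathcal L$. The remainder $e_{\mathbf W}$ vanishes if $\mathbf W$ is within $R_1$ of $\mathcal L$. By (3.7) and the choice of $D$,
$$|e_{\mathbf W}|\le p_{\mathbf W}:=\begin{cases}\lambda^N\bar z(\mathbf W),&j\le N,\\ \bar z(\mathbf W),&j>N.\end{cases}$$

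Expand each factor $\exp(e_{\mathbf W})$. Let $X'$ be the set of blocks meeting $\mathcal L$ or an open tuple. Summing over all the data that produce a given $X'$ yields a density of the form (3.2), with range $Cn$.

It remains to see that the open tuples cover a sparse set. Let $S$ be a $Cn$-separated set of blocks, with $C$ large, and let $t(\mathbf W)$ be the number of its blocks met by $\mathbf W$. If $t(\mathbf W)\ge2$, connectedness forces $j\ge Nt(\mathbf W)$. With $q=\lambda^{N/24}$ it follows that
$$\sum_{\mathbf W\text{ meeting }u}2p_{\mathbf W}\,q^{-t(\mathbf W)}\le1 .$$
In a minimal cover of $S$ by open tuples, each tuple can be assigned its own block of $S$. So the probability that $S$ is covered is at most
$$q^{|S|}\prod_{u\in S}\Big(1+\sum_{\mathbf W\text{ meeting }u}2p_{\mathbf W}\,q^{-t(\mathbf W)}\Big)\le(2q)^{|S|}.$$
Thus $X'$ is $(\lambda^{cN},Cn)$-sparse away from the boundary and the marks. We choose $N$ so that $cN\ge80d$. ∎

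## 4 The linearized flow

The bound (3.4) contracts the terms of degree at least five. In this section we control the lower degrees by translating the field. The proofs are collected in Section 4.1.

A phase need not be invariant under lattice reflections and rotations, but all its images have the same representations. Until Section 5.3, $\mathbb E$ denotes the expectation averaged over these finitely many images. It is still centred and satisfies (2.4). Define
$$\delta_hV=V(Y+h)-V(Y),\qquad\Gamma(h)=\mathbb E\,\delta_hV,\qquad \tfrac12\operatorname{Var}(\delta_{th}V)=\sum_jt^j\,\Theta_j(h).$$
Then $\Gamma$ is an interaction. By (2.4), $\|\Gamma_j-V_j\|\le C\sum_{i>j}\|V_i\|$, so $\|\Gamma\|$ and $\|V\|$ are comparable. Let $g_j(y)$ be the value per site of $\Gamma_j$ at the constant field $y\in\mathbb R^m$.

**Lemma 4.1.** *Let $(A,V)$ be a $\lambda$-representation with $\|V\|\le\lambda^{1/11}$. Let $h$ be supported in a cube of side $\ell$, with $\|h\|_\infty\le C$.*

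(a) *For $|y|\le1$ we have $\frac12y\cdot My+\sum_jg_j(y)\ge-\lambda^9$.*

(b) *If $\ell\le\lambda^{-1}$ and $F$ is smooth and local, then*
$$\big|\mathbb E\big[\partial_hF-F\,((Ah,Y)+\partial_hV)\big]\big|\le\lambda^5(\|F\|_{L^2}+\|\partial_hF\|_{L^2}).$$
*This also holds for $\mu$ itself.*

(c) *If $\ell\le K^C$ and $2\le j\le4$, the $j$-th cumulant of $(Ah,Y)$ satisfies*
$$\tfrac1{j!}\operatorname{cum}_j(Ah,Y)-\tfrac12(h,Ah)\mathbf 1_{j=2}=-\Gamma_j(h)+\Theta_j(h)+O_*\big((\|V\|\ell^d)^3+\lambda^5\big).$$

Part (a) replaces any stability assumption on the potential. Applied to small $\pm y$, it gives
$$\|\Gamma_1\|\le\lambda^4,\qquad M+\nabla^2g_2\ge-\lambda^4. \tag{4.1}$$

A representation is *normalized* if $A$ is admissible and $\|\Gamma_1\|+\|\Gamma_2\|\le\lambda^3$. After a block spin step we move the quadratic form $\Gamma_2^\flat(Y)+\frac12\lambda^4|Y|^2$ from $V^\flat$ to $\frac12(Y,A^\flat Y)$. We call the result $(A',V')$, and use primes for the associated quantities. Since $Y'$ is centred, $\Gamma'_j=\Gamma_j^\flat$ for $j\ne2$, and $\Gamma_2'(h)=-\frac12\lambda^4|h|^2$. By (4.1), $M'\ge0$.

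**Proposition 4.2.** *In Proposition 3.3, let $(A,V)$ be normalized with $\delta\le1/15$, and put $\eta=\varepsilon^2K^{3d}$. Then*
$$\|\Gamma^\flat_j-\Gamma_j\circ\mathcal A\|\le\eta,\qquad j=2,3,4. \tag{4.2}$$
*The representation $(A',V')$ is normalized with $\delta'=\delta+O_*(\eta)$, and*
$$M'=K^2M(1+K^2M)^{-1}+O_*(\eta),\qquad \|\Gamma_j'\|\lesssim\varepsilon K^{d-j(d-2)/2}\quad(j\ge3). \tag{4.3}$$
*In particular $\|V'\|\lesssim\varepsilon K$.*

An eigenvalue of $M$ is *heavy* if it is at least $\frac12$, and *light* if it is at most $\lambda^{3/2}$. By (4.3), the number of heavy eigenvalues never decreases.

A level with a normalized representation is *regular* if $\|V\|\lesssim\lambda$ and every eigenvalue is light or heavy. We then write $\Pi$ for the projection on the light eigenspaces. We write $|g_j|_\Pi$ for the maximum of $|g_j(u)|$ over unit vectors $u$ in the range of $\Pi$, or $0$ if $\Pi=0$.

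**Proposition 4.3.** *At a regular level,*
$$|g_3|_\Pi\lesssim\lambda^{5/4},\qquad g_4(u)\ge-\lambda^{3/2}-C\sum_{j\ge5}\|\Gamma_j\|\quad\text{for light unit }u, \tag{4.4}$$
*and for $j=3,4$,*
$$\|\Gamma_j'\|\lesssim K^{d-j(d-2)/2}\big(|g_j|_\Pi+K^{-2}\|\Gamma_j\|\big)+\eta. \tag{4.5}$$

Finally, the field satisfies an approximate Gaussian integration by parts. Put
$$\kappa=\lambda^{1/(10d)},\qquad G=(A+\kappa^2)^{-1}.$$

**Lemma 4.4.** *Let $A$ be admissible and $\|V\|\le\lambda^{1/5}$. Then, both for $\mu$ and for the averaged expectation,*
$$\Big|\mathbb E[Y_xF]-\sum_yG(x-y)\,\mathbb E\,\partial_yF\Big|\lesssim\kappa\Big(\|F\|_{L^2}+\sum_y\|\partial_yF\|_{L^2}\Big).$$

### 4.1 Proofs of the statements

*Proof of Lemma 4.1.* Take $\Sigma$ far from the support of $h$. Let $\chi(Y)$ be a product of smooth cutoffs over this support, each equal to $1$ for $|Y_x|\le n$ and to $0$ for $|Y_x|\ge2n$. Multiply it by the indicator that no defect lies within distance $r$ of the support. Then $\mathbb P(\chi\ne1)\lesssim\ell^d\lambda^{40d}$.

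Put $\mathcal E(h)=(Ah,Y)+\frac12(h,Ah)+\delta_hV$. Translating $Y$ in (3.2) gives
$$\mathbb E\big[\chi(Y)F(Y+h)e^{-\mathcal E(h)}\big]=\mathbb E\big[\chi(Y-h)F(Y)\big]. \tag{4.6}$$
This identity is linear in the measure, so it survives the averaging.

For (a), take $F=1$, and let $h=y$ on a cube of side $\ell\approx\lambda^{-10}$. From $e^{-t}\ge1-t$ we get $\mathbb E[\chi\mathcal E(h)]\ge\mathbb E\chi-1$. Since $\|\mathcal E(h)\|_{L^2}\lesssim\ell^d$, the Cauchy–Schwarz inequality gives $\mathbb E\,\mathcal E(h)\ge-1$. On the other hand, as $\mathbb EY=0$,
$$\mathbb E\,\mathcal E(h)=\ell^d\Big(\tfrac12y\cdot My+\sum_jg_j(y)\Big)+O_*(\ell^{d-1}).$$

For (b), replace $h$ by $th$ in (4.6) and differentiate at $t=0$. Terms containing $1-\chi$ or a derivative of $\chi$ are negligible, by Hölder's inequality and (2.4).

For (c), replace $h$ by $th$ and take $F=e^{t(Ah,Y)}$. Remove the cutoff from each Taylor coefficient in the same way. We find that the formal series $\mathbb Ee^{t(Ah,Y)-t^2(h,Ah)/2}$ and $\mathbb Ee^{-\delta_{th}V}$ agree through order four, up to $O(\lambda^5)$. The coefficients of $\delta_{th}V$ are $O_*(\|V\|\ell^d)$ in every fixed $L^p$. Taking logarithms concludes the proof. ∎

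*Proof of Proposition 4.2.* Let $h=\mathcal Ah'$. Up to truncation errors, (3.3) gives $Ah=Q^*A^\flat h'$, and therefore
$$(A^\flat h',Y')=(Ah,Y)+(A^\flat h',\zeta),\qquad (h',A^\flat h')=(h,Ah)+|A^\flat h'|^2 .$$
So the left side of Lemma 4.1(c) is the same at the two levels. If $h'$ is bounded and supported in a cube of side $\ell\le K^C$, we obtain
$$\Gamma_j^\flat(h')-\Gamma_j(h)=\Theta_j^\flat(h')-\Theta_j(h)+O_*\big((\varepsilon K^d\ell^d)^3\big). \tag{4.7}$$

For $\ell\lesssim1$ the right side is $O_*(\varepsilon^2K^{2d})$. The left side is a form of range $O_*(1)$, so polarization gives (4.2). In particular $\|\Gamma_2^\flat\|\lesssim\eta$, and the symbols of $A'$ and $A^\flat$ differ by $O_*(\eta)$ together with their second derivatives.

Now (4.3) and the bound on $Z'$ follow from Lemma A.1(c) and (3.4). The inequality $\hat A'(p)\ge c_0|p|^2$ follows from Lemma A.1(c) when $|p|\ge1/K$. For smaller $p$ we use $M'\ge0$:
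$$\hat A'(p)\ge M'+(1-\delta'-3M')|p|^2-O_*(|p|^4)\ge\tfrac12|p|^2 .\qquad∎$$

*Proof of Proposition 4.3.* The first bound in (4.4) is Lemma 4.1(a) with $y=\pm\lambda^{1/4}u$. The second is the sum of the inequalities for $y=\pm u$.

For (4.5), let $h'$ be bounded and supported on at most four sites, and put $h=\mathcal Ah'$. Lemma A.1 and the identity $Ah=Q^*A^\flat h'$ give
$$\|h\|_\infty\lesssim K^{1-d/2},\qquad\|h\|_2\lesssim K,\qquad\|Ah\|_2\lesssim K^{-1}.$$
By (3.1), $\|\nabla^2h\|_2\lesssim K^{-1}$, and hence $\|\nabla h\|_2\lesssim1$. Since $\hat A(p)-M=O_*(|p|^2)$, we also have $\|(I-\Pi)h\|_2\le2\|Mh\|_2\lesssim K^{-1}$.

Expand each monomial of $\Gamma_j(h)$ around one of its sites. The terms linear in $\nabla h$ cancel, by invariance under $x\mapsto-x$. Therefore
$$\Big|\Gamma_j(h)-\sum_xg_j(\Pi h_x)\Big|\lesssim\|\Gamma_j\|\,\|h\|_\infty^{j-2}\Big(\|h\|_2\|\nabla^2h\|_2+\|\nabla h\|_2^2+\|h\|_2\|(I-\Pi)h\|_2\Big).$$
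The last bracket is $O_*(1)$. The main term is at most $|g_j|_\Pi\|h\|_\infty^{j-2}\|h\|_2^2$. Polarization and (4.2) give (4.5). ∎

*Proof of Lemma 4.4.* Apply Lemma 4.1(b) to $h=G\delta_xe$, where $e$ is a coordinate vector. This function is bounded, and by Lemma A.1(a) it can be truncated at distance $n^2/\kappa$ with negligible error. We have $(Ah,Y)=e\cdot Y_x-\kappa^2(h,Y)$. By (2.4),
$$\mathbb E\,\kappa^4(h,Y)^2\le C\int_{[-\pi,\pi]^d}\frac{\kappa^4\,dp}{|p|^2(|p|^2+\kappa^2)^2}\le C\kappa^2 .$$
Finally, $\|\partial_hV\|_{L^2}\lesssim\lambda^{1/5}\kappa^{-d}\le\kappa$. ∎

## 5 The nonlinear flow

### 5.1 The marginal coupling

In this subsection $d=4$, where (4.5) does not contract $g_4$. Fix a real $\psi\in C_c^\infty(\mathbb R^4)$ with $\int\psi^4=1$. Put
$$\psi_s(x)=s^{-1}\psi(x/s),\qquad\Psi(x)=\int\psi(x+y)^2\psi(y)^2dy,\qquad\ell=K^{14}.$$
The running coupling is the quartic form
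$$\tilde g(u)=g_4(u)-\Theta_4(\psi_\ell u).$$

**Lemma 5.1.** *Consider a regular level with $\|\Gamma_3\|\le\lambda^{6/5}$, and a unit vector $u$. There are a number $\beta(u)=O_*(\lambda^2)$ and a function $\mathcal I$ with $\mathcal I(0)=O_*(\lambda^2)$ and*
$$\mathcal I(x)=\beta(u)|x|_2^{-4}+O_*(\lambda^2|x|^{-5})\qquad(0<|x|\le CK\ell),$$
*such that the following holds. If $\ell\le s\le K\ell$, if $h$ is supported in the ball of radius $Cs$, and if $\|h-\psi_su\|_\infty\lesssim(s\ell)^{-1}$, then*
$$\Theta_4(h)=\sum_x\mathcal I(x)\Psi(x/s)+O_*(\lambda^2/\ell).$$
*If $u$ is light, then $\beta(u)\ge c\,g_4(u)^2$.*

*Proof.* By Lemma 4.4 and induction on the degree, the moments of $Y$ of degree at most $2D$ agree up to $O_*(\kappa)$ with those of the Gaussian field of covariance $G$. Wick's theorem then shows that, up to $O_*(\lambda^2\kappa K^C)$, the number $\Theta_4(h)$ is the part of degree four in $h$ of
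$$\sum_{i\ge1}\frac1{2\,i!}\Big\langle \nabla^i\Gamma(h)-\nabla^i\Gamma(0),\ G^{\otimes i}\big(\nabla^i\Gamma(h)-\nabla^i\Gamma(0)\big)\Big\rangle .$$
Here $\nabla^i$ is the $i$-th derivative with respect to the field.

The terms of degree four pair $\Gamma_{i+a}$ with $\Gamma_{i+4-a}$, where $1\le a\le3$. Those containing $\Gamma_2$ or $\Gamma_3$ are $O_*(\lambda^{11/5}K^C)$ and can be dropped. There remain the term with $i=a=2$ and the terms with $i\ge3$.

By Lemma A.2, each remaining term is a sum over pairs of sites $x,y$. Its coefficients are $O_*(\lambda^2(1+|x-y|)^{-2i})$, and they multiply four values of $h$ within distance $r$ of $x$ or $y$. Replacing these values by $\psi_s(x)u$ or $\psi_s(y)u$ costs $O_*(\lambda^2/\ell)$. For $i\ge3$, replacing $\psi_s(x)^a\psi_s(y)^{4-a}$ by $\psi_s(x)^2\psi_s(y)^2$ costs $O_*(\lambda^2/s)$, because $|x|^{-5}$ is summable. Summing at fixed $x-y$ gives a Riemann sum for $\Psi$, and hence the stated formula.

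Only $i=2$ contributes to the leading part of $\mathcal I$. With $\mathsf H=\Pi\nabla^2g_4(u)\Pi$ and $Z_\Pi=\Pi Z\Pi$, Lemma A.2 gives
$$\beta(u)=\tfrac14(4\pi^2)^{-2}\operatorname{tr}\big(\mathsf HZ_\Pi^{-1}\mathsf HZ_\Pi^{-1}\big).$$
By (3.1), $Z_\Pi$ is close to the identity on the range of $\Pi$. For light $u$ we conclude that $\beta(u)\ge c(u\cdot\mathsf Hu)^2=144c\,g_4(u)^2$. ∎

In particular $\tilde g-g_4=O_*(\lambda^2)$ on the unit sphere.

**Proposition 5.2.** *Suppose that two consecutive levels are regular, with $\|\Gamma_3\|,\|\Gamma_3'\|\le\lambda^{6/5}$. Then, for every unit vector $u$ that is light at the first level,*
$$\tilde g'(u)\le\tilde g(u)-c\,\tilde g(u)^2\log K+\lambda^2/K .$$

*Proof.* Apply (4.7) with $j=4$ and $h'=\psi_\ell u$. Put $R=(1+K^2M)^{-1}$, so that $Ru=u+O(K^2\lambda^{3/2})$.

By (4.2), the form $\Gamma_4'-\Gamma_4\circ\mathcal A$ has norm $O_*(\lambda^2K^{12})$. Its range is $O_*(1)$. By Lemma A.1(b), its value per site at the constant field $u$ is $g_4'(u)-g_4(Ru)$. So the left side of (4.7) is
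$$g_4'(u)-g_4(u)+O_*(\lambda^2K^{-2}).$$

On the right side we may replace $\Theta_4^\flat$ by $\Theta_4'$, with error $O_*(\lambda^3K^C)$. By Lemma A.1(b), $h=\mathcal Ah'$ satisfies the hypothesis of Lemma 5.1 with $s=K\ell$. Therefore
$$\tilde g'(u)-\tilde g(u)=\Theta_4(\psi_\ell u)-\Theta_4(h)+O_*(\lambda^2K^{-2})=-\sum_x\mathcal I(x)\Big[\Psi\Big(\frac x{K\ell}\Big)-\Psi\Big(\frac x\ell\Big)\Big]+O_*(\lambda^2K^{-2}).$$
Since $\Psi(0)=1$, Frullani's integral along each ray shows that the sum equals $2\pi^2\beta(u)\log K+O_*(\lambda^2/\ell)$. ∎

### 5.2 Iteration

We group the block spin steps into *stages*. During a stage, $\lambda$ and $K$ are kept fixed.

**Proposition 5.3.** *Suppose that some level has a normalized $\lambda$-representation with $\|V\|\le\lambda$ and $\delta\le1/20$. After at least one and at most $\lambda^{-1-b}$ steps, one of the following holds:*

(A) *$\|V\|\le\lambda^{1+b/10}$, and every step was taken from a regular level;*

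(B) *the number of heavy eigenvalues has increased.*

*Throughout, $\|V\|\le\lambda^{1/5}$, and $\delta$ increases by at most $\lambda^{1/3}$. If $d\ge5$, the number of steps is bounded.*

*Proof.* Suppose first that we reach a level with $\|V\|\lesssim\lambda$ that is not regular. The largest eigenvalue that is not heavy then exceeds $\lambda^{3/2}$. After $j$ further steps, Proposition 4.2 gives $\|V\|\lesssim\lambda K^j$ and $\eta\lesssim\lambda^2K^{2j+3d}$. By (4.3), Weyl's inequality and induction, the eigenvalue of the same rank is at least
$$\min\{\tfrac12,\ \lambda^{3/2}(K^2/4)^j\}.$$
It is therefore heavy for some $j\le3/(4b)+2$. Until then $\|V\|\lesssim\lambda^{1/4-2b}$. This is case (B).

We may now assume that every level we reach with $\|V\|\lesssim\lambda$ is regular. If $d\ge5$, then (4.3)–(4.5) give $\|V'\|\lesssim\lambda/K$ after one step. This is case (A).

Let $d=4$. The same bounds give
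$$\|V'\|\lesssim|g_4|_\Pi+\lambda/K,\qquad\|\Gamma_3'\|\lesssim K\lambda^{5/4}+\|\Gamma_3\|/K. \tag{5.1}$$
The power of $n$ multiplying $|g_4|_\Pi$ does not depend on the power assumed in $\|V\|\lesssim\lambda$. After $\lceil1/b\rceil$ steps we still have $\|V\|\lesssim\lambda$, and $\|\Gamma_3\|\le\lambda^{6/5}$. The second bound persists as long as the first does.

Let $a$ be the maximum of $\tilde g$ over light unit vectors, or $0$ if there are none. By (4.3) and (4.4),
$$|g_4|_\Pi\le\max(a,0)+O_*(\lambda/K). \tag{5.2}$$
By (4.3), $\|\Pi'-\Pi\|\lesssim\eta$. The function $t\mapsto t-ct^2\log K$ is increasing for $|t|\lesssim\lambda$. So Proposition 5.2 gives
$$a'\le a-ca^2\qquad\text{as long as }a\ge\lambda^{1+b/5}.$$

Thus $a$ decreases. By (5.1) and (5.2), the bound $\|V\|\lesssim\lambda$ is preserved with a fixed power of $n$. After at most $C\lambda^{-1-b/5}$ steps we have $a<\lambda^{1+b/5}$, and one more step gives (A).

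In all cases, the increase of $\delta$ is bounded by summing $O_*(\eta)$ over the steps. ∎

**Corollary 5.4.** *For $\gamma\le\gamma_0$ and every phase, the block sides can be chosen so that each level $k$ has a normalized $\lambda_k$-representation with $\|V\|\le\lambda_k^{1/5}$. Moreover $\lambda_k,\delta\le\gamma^c$, $\lambda_{k+1}\ge\lambda_k^{1+b/10}$, and*
$$\log L_k\le\lambda_k^{-C}\quad(d=4),\qquad L_k\le\lambda_k^{-C}\quad(d\ge5). \tag{5.3}$$
*All but finitely many levels are regular.*

*Proof.* At level $0$ take $\lambda=\gamma^{1/2}$, $A=-\Delta$, $r=1$ and $P=n^{7d}$. Let $V$ be the sum over sites of the Taylor terms of degrees $1,\dots,D$ of the potential in Lemma 2.2. Then $\|V\|\le C\gamma$.

Where $|Y_x|\le P$, the Taylor remainder is at most $\lambda^N$, and we expand its exponential. The defects are the open sites, the sites with $|Y_x|>P$, and $\Sigma$. The Markov property of $\phi$ gives (3.2), and Lemma 3.1 gives sparseness. We normalize as in Section 4. This adds to $A$ a constant matrix $M$ with $0\le M\le C\gamma$, so we may take $\delta=0$.

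Now apply Proposition 5.3 repeatedly. Start the next stage with $\lambda^{1+b/10}$ in case (A), and with $\lambda^{1/5}$ in case (B). Case (B) occurs at most $m$ times. Otherwise $\log(1/\lambda)$ grows geometrically from stage to stage. Hence all the values of $\lambda$, and the sum of the increments $\lambda^{1/3}$, are at most $\gamma^c$. Summing $\log K$ over the steps gives (5.3). ∎

### 5.3 Proof of the main theorem

From now on $\mathbb E$ is the expectation in $\mu$. We first relate the mass matrix to the correlation length.

**Lemma 5.5.** *If $M\ge\theta^2$ at level $k$, where $K^{-6}\le\theta\le K^{-1}$, then $\xi\le CL_k/\theta$.*

*Proof.* Repeat Steps 1–3 of Proposition 3.3 with $H=A$, without the field $Y'$, and with blocks of side about $1/\theta$. Lemma A.1 provides the same bounds on $B$.

We obtain a random set $\mathcal D$ such that $(\sigma_{x_1},\sigma_{x_2},\mathcal D)$ has weight $\prod_Wz(W)$. Each marked spin enters only the cluster containing its mark. Away from $\Sigma$, the blocks meeting $\mathcal D$ form a $(\lambda^c,Cn)$-sparse set.

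We use a disagreement argument as in [vdB93]. Take an independent copy, denoted by tildes. Suppose the marks lie in different $R_1$-connected components of $\mathcal D\cup\tilde{\mathcal D}$. Exchange between the two copies all clusters in the component of the first mark, together with $\sigma_{x_1}$ and $\tilde\sigma_{x_1}$. This preserves the measure and reverses the sign of
$$(\sigma_{x_1}-\tilde\sigma_{x_1})\otimes(\sigma_{x_2}-\tilde\sigma_{x_2}).$$
So the covariance of the two spins is bounded by a multiple of the probability that the marks are connected.

Take $\Lambda$ large. By Lemma 3.1(a) and (d), this probability is at most $C'\lambda^{ct/n}=C'e^{-ct}$. Here $t=\theta|x_1-x_2|/L_k$, and $C'$ does not depend on $x_1,x_2$. ∎

*Proof of Theorem 2.3.* Let $k$ be the last level with $L_kK_k^2\le L$, and drop the index $k$ from its parameters. Now put $\ell=L/L_k$, so that $K^2\le\ell\le K^6$. Let $\Pi$ be the spectral projection of $M$ on $[0,1/\ell]$, and define
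$$M_L=\ell^2M,\qquad Z_L=I+\Pi(Z-I)\Pi .$$
By (3.1), $\|Z_L-I\|\le\delta+3/\ell\le\gamma^c$.

*Part 1.* We have $J_\gamma^{-1}f_L=f_L-\gamma^{-2}\Delta f_L$. The definition of $\phi$ and (2.2) therefore give
$$\|X_L(f)-(f_L,Y^{(0)})\|_{L^2}\le C_f(\gamma L)^{-1}.$$
Replacing $f_L$ by a function constant on blocks of side $L_k$, and adding the block spin noises, gives
$$\|(f_L,Y^{(0)})-(f_\ell,Y^{(k)})\|_{L^2}\le C_f/\ell .$$

Put $v=(f_\ell,Gf_\ell)$ and $u(t)=\mathbb Ee^{it(f_\ell,Y^{(k)})}$. Lemma 4.4 gives $|u'(t)+tvu(t)|\le C_f\kappa K^C$ for $|t|\le1$. Hence $|u(1)-e^{-v/2}|\le C_f\lambda^c$. The same lemma with $F=(f_\ell,Y^{(k)})$ shows that the variance is within $C_f\lambda^c$ of $v$.

It remains to compare $v$ with $v_{M_L,Z_L}(f)$. By Poisson summation, the decay of $\hat f$ and (3.1),
$$v=\int_{|p|\le\ell^{1/8}}\hat f(p)^*\big(\ell^2\hat A(p/\ell)+\ell^2\kappa^2\big)^{-1}\hat f(p)\,\frac{dp}{(2\pi)^d}+O(C_f/\ell).$$
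Dropping $\ell^2\kappa^2$ costs at most $C_f\ell\kappa$. In the domain of integration, $\ell^2\hat A(p/\ell)=M_L+Z|p|^2+O(|p|^2/\ell)$. Furthermore,
$$\pm(Z-Z_L)\le C\ell^{-1/4}+C\ell^{1/4}(I-\Pi),\qquad I-\Pi\le M_L/\ell .$$
So $\ell^2\hat A(p/\ell)$ lies between $(1\pm C\ell^{-1/4})(M_L+Z_L|p|^2)$. The total error is $C_f((\gamma L)^{-1}+\lambda^c)$, and (5.3) gives the stated rate.

*Part 2.* Apply Lemma 5.5 with $\theta=C_1/\ell$, where $C_1$ is a large constant. If $M_L\ge C_1^2$, then $\xi\le CL/C_1<L$.

*Part 3.* From some level on, all levels are regular and $\Pi$ is the projection on the light eigenspaces. By Proposition 4.2 and Lemma A.1(c), one step changes $\Pi$ and $\Pi Z\Pi$ by $O_*(K^2\lambda^{3/2})$. A stage has at most $\lambda^{-1-b}$ steps, so these changes are summable. Let $\Pi_\infty$ and $Z_\infty$ be the limits.

The light eigenvalues of $M_L$ are at most $K^{12}\lambda^{3/2}$ and tend to $0$. The heavy ones are at least $\ell^2/2$ and tend to $\infty$. Part 1 therefore gives the convergence, with $\mathsf S=Z_\infty^{-1}$ on the range of $\Pi_\infty$ and $\mathsf S=0$ on its orthogonal complement.

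If $\xi=\infty$, then $\Pi_\infty\ne0$ by part 2. If $\xi<\infty$, then $\mathbb EX_L(f)^2=O(L^{-2})$, so $\mathsf S=0$. ∎

## Appendix A. Estimates on the kernels

**Lemma A.1.** *Let $A$ be admissible, and let the operators in (3.3) be untruncated. Put $R=(1+K^2M)^{-1}$.*

(a) *We have $cK^{-2}\le H\le C$. At distance $t$ on the fine lattice, the kernels of $H^{-1}$, $B$, $\mathcal A$ and $A^\flat$ are bounded by $K^Ce^{-ct/K}$. If $B$ is truncated and restricted to a cube, its inverse is dominated by a convolution kernel of $\ell^1$ norm $K^C$.*

*For $\theta\le1/K$, the bounds on $H^{-1}$ and $B$ also hold with $K$ replaced by $1/\theta$ in two cases: for $H=A+\theta^2$, and for $H=A$ when $M\ge\theta^2$.*

(b) *We have $\|B\delta_x\|_2\le C$, $\|\mathcal A\|_{2\to2}\le CK$ and $|\mathcal A(x,u)|\le CK^{1-d/2}$. The operator $\mathcal A$ maps the constant field $y$ to the constant field $K^{1-d/2}Ry$.*

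(c) *We have $2c_0|p|^2\le\hat A^\flat(p)\le1$ and $M^\flat=1-R$. Moreover,*
$$\pm(Z^\flat-RZR)\le\tfrac12M^\flat,\qquad\pm(Z^\flat-I)\le\delta+3M^\flat .$$

*Proof.* (a) The operator $K^2Q^*Q$ is the projection on fields constant on blocks. So the lower bound on $H$ is the Poincaré inequality in each block.

We use the Combes–Thomas method [CT73]. Conjugate by $e^{a\cdot x}$, with $|a|\le1/K$. Since $\|Z\|\le C$, the Hermitian part of the conjugate of $A$ has symbol at least
$$\hat A(p)-C|a|^2-O_*(|a|^2|p|^2)\ge\tfrac12\hat A(p)-C|a|^2 .$$
The Hermitian part of $Q^*Q$ changes by $O(|a|^2)$. Thus, for $|a|\le c/K$, the conjugate of $(H+t^2)^{-1}$ has norm at most $(cK^{-2}+t^2)^{-1}$. Together with $B=\frac2\pi\int_0^\infty(H+t^2)^{-1}dt$, this gives the decay.

The truncated and restricted $B$ has range $Kr_1$ and spectrum in $[c,CK]$. Its inverse is therefore controlled by a Neumann series.

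In the two massive cases, $\hat H(p)\ge c\theta^2$. This follows from ellipticity for $|p|\ge\theta$, and from (3.1) and the Taylor expansion for $|p|\le\theta$. The same argument then applies.

(b), (c) The first two bounds in (b) follow from $H^{-1}\le A^{-1}$, from (a), and from $\|Q\|=1/K$.

Put $T(p)=K^2\hat A(p/K)$ and $\chi(p)=\prod_i\sin(p_i/2)/(K\sin(p_i/2K))$. For $p\in[-\pi,\pi]^d$ write $p_l=p+2\pi l$, where $|l|<K/2$. Then $\sum_l\chi(p_l)^2=1$, and Fourier transformation gives
$$\hat A^\flat(p)^{-1}=1+\chi(p)^2T(p)^{-1}+\mathcal N(p),\qquad\mathcal N(p)=\sum_{l\ne0}\chi(p_l)^2T(p_l)^{-1},$$
$$\mathcal A(x,0)=K^{1-d/2}\int\sum_le^{ip_l\cdot x/K}\chi(p_l)\,T(p_l)^{-1}\hat A^\flat(p)\,\frac{dp}{(2\pi)^d}.$$

By (3.1), $T(p)\ge\frac12|p|^2$ for $|p|\le K^{1/2}$, and $T(p)\ge c_0|p|^2$ in general. Hence $T(p_l)\ge\frac12|p|^2$ for every $l$, and $\hat A^\flat(p)\ge(1+2|p|^{-2})^{-1}\ge2c_0|p|^2$.

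In the formula for $\mathcal A$, the terms with $l\ne0$ are bounded by $C|l|^{-2}\prod_i(1+|l_i|)^{-1}$, which is summable. The term with $l=0$ is bounded because $\chi(p)\ge c$ and $\chi^2T^{-1}\hat A^\flat=1-(1+\mathcal N)\hat A^\flat$. The action on constants, and the value of $M^\flat$, follow from $H\mathcal A=Q^*$.

Finally, near $p=0$,
$$\chi(p)^2=1-c_K|p|^2+O(|p|^4),\qquad\mathcal N(p)=\mathcal N_2|p|^2+O(|p|^4),$$
where $0\le c_K\le\frac1{12}$ and $0\le\mathcal N_2\le\frac1{12}$. Expanding the inverse gives
$$Z^\flat=RZR+c_KM^\flat R-M^\flat\mathcal N_2M^\flat .$$
This holds first for invertible $M$, and then in general by continuity. It proves the first bound on $Z^\flat$. The second follows from $0\le1-R^2\le2M^\flat$ and $\pm R(Z-I)R\le\delta+3K^{-2}M^\flat$. ∎

**Lemma A.2.** *Let $d=4$ and consider a regular level. Then $G$ is bounded, and for $0<|x|\le\kappa^{-1/2}$,*
$$G(x)=\frac{Z_\Pi^{-1}}{4\pi^2|x|_2^2}+O_*(|x|^{-3}).$$
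*The inverse is taken on the range of $\Pi$ and extended by zero.*

*Proof.* Let $\hat G_0(p)=(\Pi M\Pi+\kappa^2+Z_\Pi|p|^2)^{-1}$ on the range of $\Pi$, extended by zero. Let $\vartheta$ be a fixed smooth cutoff equal to $1$ near $p=0$.

For $|p|\le n^{-C}$, the heavy block of $\hat A+\kappa^2$ is at least $\frac14$. The off-diagonal blocks are $O_*(|p|^2)$, and the light block is $\hat G_0^{-1}+O_*(|p|^4)$. The Schur complement formula gives
$$|\partial^\alpha(\hat G-\vartheta\hat G_0)|\lesssim|p|^{-|\alpha|},\qquad|\alpha|\le3 .$$
For larger $p$ the same bound follows from ellipticity.

The third derivatives of $\hat G-\vartheta\hat G_0$, and those of $(1-\vartheta)\hat G_0$ on $\mathbb R^4$, are therefore integrable. Three integrations by parts show that $G(x)$ differs from the inverse Fourier transform of $\hat G_0$ by $O_*(|x|^{-3})$. After diagonalization, that transform consists of continuum Yukawa potentials with masses $O(\kappa)$. Each equals $(4\pi^2|x|_2^2)^{-1}+O(\kappa/|x|)$. ∎
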